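\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\dO}{d_\Omega}
\DeclareMathOperator{\spt}{Spt}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}}

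\title[Sharp concentration in the matching problem]{A Calder\'on--Zygmund estimate for optimal $p$-transport and sharp concentration in the matching problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of the fluctuations of the random bipartite matching cost for every exponent $p>1$, on the torus and on the cube, in every dimension $d\ge3$. For $L^d$ pairs of points at unit density, the variance of the cost per pair is comparable to $L^{-2}$ if $d=3$, to $L^{-4}\log L$ if $d=4$, and to $L^{-d}$ if $d\ge5$. This improves a bound of Goldman, Koch and Trevisan by a power of $L$. We also bound all moments of the optimal displacement with no logarithmic loss, which proves a conjecture of D'Achille, Mattesini and Trevisan for every $p>1$. The proof rests on a deterministic Calder\'on--Zygmund inequality for optimal plans and on a Hilbert--Schmidt estimate for the Green matrix of semi-discrete transport.
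\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $\Omega$ be either the flat torus $\T_L=(\R/L\Z)^d$ or the cube $[0,L]^d$, with its usual distance $\dO$. Here $d\ge3$, $L\ge2$, and $n=L^d$ is an integer. Given $2n$ independent uniform points $X_1,\dots,X_n,Y_1,\dots,Y_n$ in $\Omega$, put $\lambda=\sum_i\delta_{X_i}$ and $\mu=\sum_j\delta_{Y_j}$. For $p>1$, the matching cost per pair is
\[
F_{L,p}=\frac1{L^d}W_p^p(\lambda,\mu)=\min_{\iota\in S_n}\frac1n\sum_{i=1}^n\dO(X_i,Y_{\iota(i)})^p ,
\]
and $\pi_p$ stands for the optimal coupling. The mean of $F_{L,p}$ is of order one, see \cite{BB,GT}. We identify the size of its fluctuations. Set
\[
\Lambda_L=\begin{cases}L&\text{if }d=3,\\ \log L&\text{if }d=4,\\ 1&\text{if }d\ge5.\end{cases}
\]

\begin{theorem}\label{thm:concentration}
Let $d\ge3$, $p>1$ and $q\ge1$. There is $C=C(d,p,q)$ such that, on the torus and on the cube, for all $L\ge2$ with $L^d\in\N$,
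\[
\frac1C\Big(\frac{\Lambda_L}{L^d}\Big)^{\frac12}\le\EE\big[|F_{L,p}-\EE F_{L,p}|^q\big]^{\frac1q}\le C\Big(\frac{\Lambda_L}{L^d}\Big)^{\frac12}.
\]
In particular, $\Var(F_{L,p})$ is bounded above and below by constant multiples of $L^{-d}\Lambda_L$.
\end{theorem}

Concentration of $F_{L,p}$ was first known for $p<d$, see \cite{GT} and the discussion in \cite{DMT}. D'Achille, Mattesini and Trevisan \cite{DMT} extended it to $p<d^2/2$. Goldman, Koch and Trevisan \cite{GKT} then reached all $p\ge2$ on the torus, with the bound
\begin{equation}\label{eq:GKT}
\Var(F_{L,p})\le CL^{2-d}(\log L)^{2(p-1)(1+\frac1d)} .
\end{equation}
Both \cite{DMT} and \cite{GKT} use the Poincar\'e inequality in the positions of the points, which cannot go below $L^{2-d}$. Apart from logarithms, Theorem \ref{thm:concentration} improves \eqref{eq:GKT} by a factor $L$ for $d=3$ and $L^2$ for $d\ge4$, and shows that no further gain is possible.

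To our knowledge, sharp results in dimension $d\ge3$ were available only for $p=2$. For the quadratic cost between one sample and the uniform measure on the torus, Feng and Mordant \cite{FM} ($d\le4$) and Feng \cite{Feng} ($d\ge5$) found the same three orders for the variance. They also obtained the limit laws, which we do not address here.

Our second result, which is used in the proof of the first, concerns the length of the optimal edges.

\begin{theorem}\label{thm:main}
Let $d\ge3$, $p>1$ and $q\ge1$. There is $C=C(d,p,q)$ such that, on the torus and on the cube, for all $L\ge2$ with $L^d\in\N$,
\[
\EE\Big[\frac1{L^d}\int_{\Omega\times\Omega}\dO(x,y)^q\,d\pi_p\Big]\le C .
\]
\end{theorem}

On the cube, this is the $p\to q$ transfer principle of \cite[Conjecture 1.1]{DMT}, of which only the endpoint $p=1$ is left open. It was obtained in \cite[Theorem 1.2]{GKT} on the torus, for $p\ge2$, with an extra factor $(\log L)^{q(1+1/d)}$. See \cite{GH} for earlier displacement estimates when $p=2$. We deduce Theorem \ref{thm:main} from an inequality valid for arbitrary measures. For a coupling $\pi$ and $z\in\Omega$ let
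\[
D_\pi(z)=\sup\big\{\dO(x,y)\colon(x,y)\in\spt\pi,\ \min(\dO(x,z),\dO(y,z))\le\dO(x,y)\big\},
\]
with $\sup\emptyset=0$. Thus
\begin{equation}\label{eq:Dprop}
\dO(x,y)\le D_\pi(z)+\min(\dO(x,z),\dO(y,z))\qquad\text{for all }(x,y)\in\spt\pi,\ z\in\Omega .
\end{equation}

\begin{theorem}\label{thm:CZ}
Let $d\ge2$ and $1<p<q<\infty$. There is $C=C(d,p,q)$ with the following property. If $L>0$, if $\lambda,\mu$ are measures of mass $L^d$ on $\Omega$, and if $\pi$ is optimal for $W_p(\lambda,\mu)$, then
\[
\int_{\Omega\times\Omega}\dO(x,y)^q\,d\pi+\int_\Omega D_\pi^q\,dz\le C\big(W_q^q(\lambda,dx)+W_q^q(\mu,dx)\big).
\]
\end{theorem}

Like the regularity theory of \cite{GKT}, Theorem \ref{thm:CZ} relies on harmonic approximation, introduced in optimal transport in \cite{GO,GHO} and extended to $p$-costs in \cite{Koch}. In \cite{GKT} the mean displacement around a point is followed through all dyadic scales, and its drift produces a logarithm. We estimate instead the measure of the set where the displacement is large, by the level set method of Caffarelli and Peral \cite{CP}. A qualitative harmonic approximation is enough for this. We prove it by compactness, for all $p>1$, working with the Hopf--Lax evolution of the Kantorovich potential (compare its use in \cite{AST}).

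For Theorem \ref{thm:concentration}, we start from an observation of Xu \cite{Xu}. If all points but $Y_n$ are frozen, the partner of $Y_n$ is given by a semi-discrete optimal map whose cell volumes have exactly the Dirichlet law. The cost, as a function of $Y_n$, is the potential of this map. As in \cite{Feng}, we then use that the response of the potential to a change of volumes is the inverse $G$ of a graph Laplacian \cite{KMT}. This parallels the role of the Green function in stochastic homogenization \cite{GlO}. In \cite{Feng}, $G$ is controlled through return probabilities of a random walk. We dominate it by a Gram matrix of explicit flows, which gives the right Hilbert--Schmidt norm for all $p>1$ and $d\ge3$. A Hardy inequality for exponential variables turns this into a bound on the potential. The lower bound comes from the low Fourier modes of the second Hoeffding component, in the spirit of \cite{FM}.

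Section \ref{sec:prelim} fixes the notation and sets up semi-discrete transport. In Section \ref{sec:deterministic} we prove Theorem \ref{thm:CZ} and the estimates on $G$. Section \ref{sec:higher} is devoted to Theorem \ref{thm:main} and Section \ref{sec:concentration} to Theorem \ref{thm:concentration}. Appendix \ref{app:dirichlet} gives a short proof of Xu's observation.

\section{Preliminaries}\label{sec:prelim}

We fix $p>1$ and set $p'=p/(p-1)$, $c(z)=|z|^p/p$ and $c^\ast(z)=|z|^{p'}/p'$. The notation $A\les B$ stands for $A\le CB$, and $A\simeq B$ for $A\les B\les A$. The constant $C$ may change from line to line. Unless a subscript says otherwise, it depends only on $d$, $p$ and the order of the moment under consideration.

\subsection{Notation}
Let $\cG$ be the group of translations by $L\Z^d$ if $\Omega$ is the torus, and the group generated by the reflections in the faces if $\Omega$ is the cube. In both cases $\Omega=\R^d/\cG$ and $\dO(x,y)=\min_{\gamma\in\cG}|x-\gamma y|$. We identify a function on $\Omega$ with its $\cG$-invariant lift to $\R^d$. This lift is also a function on $\T_{2L}$, and $\int_{\T_{2L}}=2^d\int_\Omega$.

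Euclidean balls are denoted by $B_r(z)$, or $B_r$ if $z=0$, and balls of $\Omega$ by $B(z,r)$. For $L\ge2$ we have $|B(z,r)|\les r^d$ and $|B(z,1)|\simeq1$. We write $\cM$ for the centred Hardy--Littlewood maximal operator on $\R^d$.

\subsection{Semi-discrete transport}\label{sec:semi}
Fix distinct points $x_1,\dots,x_n\in\Omega$, where $n=L^d$. Put $c_i=\dO(x_i,\cdot)^p/p$ and $c_{ij}=c_i-c_j$. For $\varphi\in\R^n$ let
\[
\psi_\varphi=\min_i\,(c_i-\varphi_i).
\]
The cell $C_i$ is the set where $i$ is the only minimizer, and $m_i=m_i(\varphi)=|C_i|$. For $h\in\R^n$ we write $\hat h=\sum_ih_i\one_{C_i}$ and $\bar h=\frac1n\sum_im_ih_i$.

\subsubsection{The Laplacian}
After removing finitely many hyperplanes (the cut loci, or $\partial\Omega$), $\Omega$ is a finite union of open boxes. On each of them, for $i\ne j$, we have $c_{ij}=c(\cdot-x)-c(\cdot-x')$ for some lifts $x\ne x'$ of $x_i,x_j$. This function is $C^1$ on $\R^d$ and has no critical point, since $\nabla c$ is injective. Hence, for fixed $(x_i)$, the level sets of $c_{ij}$ have uniformly bounded $\Hd$-measure. By the coarea formula, $\sum_im_i=n$ and $m$ is Lipschitz in $\varphi$. By dominated convergence, the derivative of $\varphi\mapsto\psi_\varphi\in L^2(\Omega)$ in the direction $h$ is $-\hat h$.

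Let $\Gamma_{ij}$ be the set of points of the open boxes at which the minimizers are exactly $i$ and $j$. Define conductances, a symmetric matrix $\cL$ and a measure $\sigma$ by
\[
\kappa_{ij}=\int_{\Gamma_{ij}}\frac{d\Hd}{|\nabla c_{ij}|},\qquad
\langle h,\cL h\rangle=\sum_{i<j}\kappa_{ij}(h_i-h_j)^2,\qquad
\sigma=\sum_{i<j}|\nabla c_{ij}|\,\Hd\llcorner\Gamma_{ij}.
\]
We call $\varphi$ \emph{regular} if $m$ is differentiable at $\varphi$ with differential $\cL$, and if $\Hd$-almost every point with several minimizers lies in some $\Gamma_{ij}$.

Almost every $\varphi$ is regular. Indeed, the coarea formula for $c_{ij}$ gives $\partial m_i/\partial\varphi_j=-\kappa_{ij}$ a.e.\ for $i\neq j$, and the diagonal entries follow from $\sum_im_i=n$; compare \cite{KMT}. For the second condition, note that a set of finite $\Hd$-measure meets all but countably many level sets of a given function in a null set. Apply this to the removed hyperplanes with the function $c_{ij}$, and to a level set of $c_{ij}$ with the function $c_{il}$.

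\subsubsection{The Green matrix}
Let $\varphi$ be regular, with all $m_i>0$. Let $\xi_i$ be the gradient field on $\T_{2L}$ such that $-\nabla\cdot\xi_i$ is the lift of $m_i^{-1}\one_{C_i}-n^{-1}$. It is continuous, and on the cube it is tangent to $\partial\Omega$ by symmetry. The standard gradient bound for the Green function of the torus gives
\begin{equation}\label{eq:xi}
|\xi_i(z)|\les\fint_{C_i}\dO(z,y)^{1-d}\,dy .
\end{equation}
The function $\hat h$ has bounded variation, and its derivative consists of the jumps $h_j-h_i$ across the $\Gamma_{ij}$. Integrating by parts, $h_i-\bar h=\int_\Omega\xi_i\cdot dD\hat h$. By the Cauchy--Schwarz inequality, for all $a,h\in\R^n$,
\begin{equation}\label{eq:flow}
\Big(\sum_ia_i(h_i-\bar h)\Big)^2\le\langle h,\cL h\rangle\langle a,Ma\rangle,\qquad\text{where } M_{ij}=\int\xi_i\cdot\xi_j\,d\sigma .
\end{equation}
In particular, the kernel of $\cL$ consists of the constant vectors. We define $Ga$ as the unique $h$ with
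\[
\cL h=a-\frac mn\sum_ia_i,\qquad\bar h=0 .
\]
Since $\langle a',Ga\rangle=\langle\cL Ga',Ga\rangle$, the matrix $G$ is symmetric and nonnegative. Take $h=Ga$ in \eqref{eq:flow}, and expand $\langle Ga-h,\cL(Ga-h)\rangle\ge0$ for general $h$. This gives the Thomson and Dirichlet principles in the form
\begin{equation}\label{eq:principles}
2\sum_ia_i(h_i-\bar h)-\langle h,\cL h\rangle\le\langle a,Ga\rangle\le\langle a,Ma\rangle\qquad\text{for all }a,h\in\R^n.
\end{equation}

\subsubsection{Dependence on the masses}
Let $\Delta_n=\{m\in(0,\infty)^n\colon\sum_im_i=n\}$. By Kantorovich duality \cite[Chapter 5]{Villani}, every $m\in\Delta_n$ equals $m(\varphi)$ for some $\varphi$, and sending each $C_i$ to $x_i$ is the unique optimal transport from $dx$ to $\sum_im_i\delta_{x_i}$. This determines $\nabla\psi_\varphi$, hence $\varphi$ up to an additive constant. We normalize by $\int_\Omega\psi_\varphi=0$ and write $\psi=\psi_\varphi$. Then $|\psi|+|\varphi_i|\les L^p$, and
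\begin{equation}\label{eq:dualcost}
\sum_i\int_{C_i}c_i=\sum_im_i\varphi_i .
\end{equation}
We parametrize the masses by $w\in(0,\infty)^n$, setting $|w|=\sum_iw_i$ and $m=nw/|w|$, and we write $\partial_i=\partial/\partial w_i$.

\begin{lemma}\label{lem:derivative}
The maps $w\mapsto\varphi$ and $w\mapsto\psi\in L^2(\Omega)$ are locally Lipschitz. For a.e.\ $w$, the vector $\varphi$ is regular and
\begin{equation}\label{eq:derivative}
\partial_i\varphi_j=\frac n{|w|}G_{ij},\qquad\partial_i\psi=-\frac n{|w|}\sum_jG_{ij}\one_{C_j},\qquad\partial_i\Big(\sum_jw_j\varphi_j\Big)=\varphi_i .
\end{equation}
As $w_i\to0$, the function $\psi$ and the numbers $\varphi_j$, $j\ne i$, have limits which do not depend on $x_i$.
\end{lemma}

\begin{proof}
By boundedness and uniqueness, $\varphi$ is continuous in $m\in\Delta_n$. On a small ball around a given $\varphi$, the $m_i$ are bounded below and $\sigma(\Omega)$ is bounded, so $M$ is bounded. By \eqref{eq:flow}, $\cL$ is uniformly positive modulo constants a.e.\ in this ball. Hence $\varphi\mapsto m$ is strongly monotone there, modulo constants, and its inverse is locally Lipschitz. As $\varphi\mapsto m$ is Lipschitz, the non-regular $\varphi$ give a null set of masses.

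Differentiating $m(\varphi)=nw/|w|$ and $\int\psi_\varphi=0$ gives the first two formulas. The third follows from $\sum_jm_jG_{ij}=0$.

Finally, let $\varphi^\ast$ be a limit point of $\varphi$ as $w_i\to0$. Then $m_i(\varphi^\ast)=0$, so the index $i$ can be dropped from the minimum defining $\psi_{\varphi^\ast}$. Thus $(\varphi_j^\ast)_{j\ne i}$ is the unique normalized solution of the problem without $x_i$.
\end{proof}

\section{The deterministic input}\label{sec:deterministic}

\subsection{Harmonic approximation}
For a bounded Lipschitz function $f$ on $\R^d$ and $t>0$, let
\[
f_t(z)=\min_{x}\big(f(x)+t^{1-p}c(z-x)\big).
\]
This is the Hopf--Lax semigroup. The function $f_t(z)$ is Lipschitz in $(t,z)$ and satisfies $\partial_tf_t+c^\ast(\nabla f_t)=0$ a.e., see \cite[Section 3.3]{Evans}. We set
\[
\Sigma=\{(x,y)\colon f_1(y)=f(x)+c(y-x)\},\qquad\rho(z)=\inf_{(x,y)\in\Sigma}\big(|z-x|+|z-y|\big).
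\]
The function $\rho$ is bounded and $2$-Lipschitz. It controls both the potential and the displacement.

\begin{lemma}\label{lem:rho}
\begin{enumerate}
\item For $\tau\in(0,\frac12)$ and $t\in[\tau,1-\tau]$ we have, almost everywhere, $|\nabla f_t|\le C_\tau\rho^{p-1}$ and $|f_t-f_{1/2}|\le C_\tau\rho^p$.
\item If $(x,y)\in\Sigma$ and $\min(|x-z|,|y-z|)\le|x-y|$, then $|x-y|\les\cM\rho(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t\in(0,1)$, let $x'$ be a minimizer for $f_t(z)$, and let $(x,y)\in\Sigma$. We add the inequalities
\[
f(x')+t^{1-p}c(z-x')\le f(x)+t^{1-p}c(z-x),\qquad f(x)\le f_1(y)\le f(x')+c(y-x').
\]
This gives $|z-x'|\le|z-x|+t^{1/p'}|y-x'|$. By the triangle inequality,
\begin{equation}\label{eq:minimizer}
(1-t^{1/p'})|z-x'|\le\rho(z).
\end{equation}
Where $f_t$ is differentiable, $\nabla f_t(z)=t^{1-p}\nabla c(z-x')$. This proves the first bound in (1). The second follows from the Hamilton--Jacobi equation.

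For (2) we consider the midpoint $z_0=(x+y)/2$, as in \cite[Lemma 2.3]{DMT}. Since $f_1(y)\le f_{1/2}(z_0)+\frac12c(y-x)$, the point $x$ is a minimizer for $f_{1/2}(z_0)$. By \eqref{eq:minimizer}, $\rho(z_0)\ges|x-y|$. As $\rho$ is Lipschitz, $\rho\ges|x-y|$ on a ball of radius $\simeq|x-y|$ around $z_0$. Since $|z-z_0|\le2|x-y|$, the claim follows.
\end{proof}

A \emph{configuration} is a pair $(f,P)$, where $f$ is as above and $P$ is a measure on quadruples $(a,x,y,b)\in(\R^d)^4$ with two properties: the $a$-marginal and the $b$-marginal of $P$ are the Lebesgue measure, and $(x,y)\in\Sigma$ for $P$-a.e.\ quadruple. We write
\[
u=y-x,\qquad v=|x-a|+|y-b|,\qquad\#_r=\{a\in B_r\text{ or }b\in B_r\}.
\]
By the definition of $\rho$ and Lemma \ref{lem:rho}(2), we have $P$-a.e.
\begin{equation}\label{eq:urho}
\rho(a)\le|u|+2v,\qquad|u|\les v+\min(\cM\rho(a),\cM\rho(b)).
\end{equation}
Let $V(z)^p$ be the sum of the conditional averages of $v^p$ given $a=z$ and given $b=z$. Then $\int_{\#_r}v^p\,dP\le\int_{B_r}V^p$. Configurations can be translated, and dilated by replacing $f$ with $R^{-p}f(R\,\cdot)$. Under dilation, $\rho$, $u$, $v$ and $V$ scale as lengths.

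\begin{proposition}\label{prop:harm}
There is $K=K(d,p)$, and for every $\theta>0$ there is $\delta>0$, such that the following holds. If $0<s\le\delta R$ and a configuration satisfies
\[
\sup_{r\ge R}\fint_{B_r}\rho^p\le s^p,\qquad\fint_{B_{3R}}V^p\le(\delta s)^p,
\]
then $\int_{B_R\cap\{\rho>Ks\}}\rho^p\le\theta s^p|B_R|$.
\end{proposition}

\begin{proof}
We may take $R=1$. Consider a sequence of configurations satisfying the hypotheses with $\delta\to0$, and hence $s\to0$; we omit the index. It suffices to show that, for some $K=K(d,p)$, along a subsequence,
\begin{equation}\label{eq:goal}
\int_{B_1\cap\{\rho>Ks\}}\rho^p=o(s^p).
\end{equation}

\step{1}{Compactness.} Since $\rho$ is $2$-Lipschitz and $\int_{B_4}\rho^p\to0$, we have $\sup_{B_3}\rho\to0$. On $B_3$ we have $\cM\rho\les\cM(\rho\one_{B_6})+s$. So the maximal theorem and \eqref{eq:urho} give
\begin{equation}\label{eq:apriori}
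P(\#_3)\les1,\qquad\int_{\#_3}v^p\,dP=o(s^p),\qquad\int_{\#_3}\big(|u|^p+|b-a|^p\big)\,dP\les s^p .
\end{equation}
Along a subsequence, the conditional average of $u/s$ given $a$ converges weakly in $L^p(B_3)$ to a field $j$.

Add a constant to $f$ so that $\int_{B_3}f_{1/2}=0$, and let $g_t=s^{1-p}f_t$. By Lemma \ref{lem:rho}(1), we may assume that $g_{1/2}\to g$ in $L^{p'}(B_3)$, with $\|\nabla g\|_{L^{p'}(B_3)}\les1$. By the same lemma, for each $t\in(0,1)$ the gradients $\nabla g_t$ are bounded in $L^{p'}(B_3)$, and
\[
\|g_t-g_{1/2}\|_{L^{p'}(B_3)}\le C_t\,s^{1-p}\|\rho\|_{L^p(B_3)}^{p-1}\sup_{B_3}\rho\to0 .
\]
Hence, for every $t\in(0,1)$, $g_t\to g$ strongly in $L^{p'}(B_3)$ and weakly in $W^{1,p'}(B_3)$.

\step{2}{The limiting flux.} Let $\zeta\in C_c^\infty(B_3)$. Then
\[
|\zeta(b)-\zeta(a)-\nabla\zeta(a)\cdot u|\le C_\zeta\big(v+|b-a|^{\min(p,2)}\big)\one_{\#_3},
\]
and the right-hand side has integral $o(s)$ by \eqref{eq:apriori}. Since $\int(\zeta(b)-\zeta(a))\,dP=0$, we get $\nabla\cdot j=0$ in $B_3$. Moreover, if $\chi\to\chi_0$ in $L^{p'}(\R^d)$ along the sequence, then
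\begin{equation}\label{eq:commutator}
\lim\int\frac{\zeta(b)-\zeta(a)}s\,\chi(a)\,dP=\lim\int\frac{\zeta(b)-\zeta(a)}s\,\chi(b)\,dP=\int\chi_0\,\nabla\zeta\cdot j .
\end{equation}
To see this, note that the quotient is supported in $\#_3$ and bounded in $L^p(P)$. By H\"older's inequality and density, we may therefore assume that $\chi=\chi_0\in C_c^\infty(\R^d)$. The limit of the first integral then follows from the preceding estimate. The second integral has the same limit because $\chi_0(b)-\chi_0(a)\to0$ in $L^{p'}(P\llcorner\#_3)$.

\step{3}{The energy inequality.} Fix $\tau\in(0,\frac12)$ and $0\le\eta\in C_c^\infty(B_3)$ with $\eta=1$ on $B_2$. We have $f_1(y)\le f_{1-\tau}(b)+\tau^{1-p}c(y-b)$ and $f_\tau(a)\le f(x)+\tau^{1-p}c(a-x)$. Therefore, $P$-a.e.,
\[
c(u)=f_1(y)-f(x)\le f_{1-\tau}(b)-f_\tau(a)+\tau^{1-p}v^p .
\]
Multiply by $s^{-p}\eta(a)\eta(b)$ and integrate. Using the marginals of $P$ and the Hamilton--Jacobi equation, we find
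\begin{align*}
\int\eta(a)\eta(b)c(u/s)\,dP\le{}&-\int_\tau^{1-\tau}\!\!\int\eta^2c^\ast(\nabla g_t)\,dz\,dt\\
&-\int\frac{\eta(b)-\eta(a)}s\big[(\eta g_{1-\tau})(b)+(\eta g_\tau)(a)\big]\,dP+o(1).
\end{align*}
By weak lower semicontinuity and Fatou's lemma, the upper limit of the first term is at most $-(1-2\tau)\int\eta^2c^\ast(\nabla g)$. By \eqref{eq:commutator} and $\nabla\cdot j=0$, the second term tends to $-2\int\eta g\nabla\eta\cdot j=\int\eta^2\nabla g\cdot j$. Letting $\tau\to0$ afterwards, we obtain
\begin{equation}\label{eq:energy}
\limsup\int\eta(a)\eta(b)c(u/s)\,dP\le J(\nabla g),\qquad\text{where } J(\xi)=\int\eta^2\big(\xi\cdot j-c^\ast(\xi)\big).
\end{equation}

\step{4}{Conclusion.} Let $\Xi(z,\xi)=c(z)+c^\ast(\xi)-z\cdot\xi\ge0$. For a fixed field $\xi\in L^{p'}(B_3)$, \eqref{eq:apriori} and dominated convergence show that $\eta(a)(\eta(b)-\eta(a))\xi(a)\to0$ in $L^{p'}(P)$. Together with \eqref{eq:energy}, this gives
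\begin{equation}\label{eq:gap}
0\le\limsup\int\eta(a)\eta(b)\,\Xi\big(u/s,\xi(a)\big)\,dP\le J(\nabla g)-J(\xi).
\end{equation}
Thus $\nabla g$ maximizes $J$, so that $j=|\nabla g|^{p'-2}\nabla g$ in $B_2$. Hence $g$ is $p'$-harmonic in $B_2$. Such functions satisfy $\sup_{B_1}|\nabla g|\les\|\nabla g\|_{L^{p'}(B_2)}$, see \cite{DiB,Lewis}, and the last norm is $\les1$. So there is $K_0=K_0(d,p)$ such that $\Xi(z,\nabla g(a))\ge c(z)/2$ for $a\in B_1$ and $|z|>K_0$. Taking $\xi=\nabla g$ in \eqref{eq:gap} yields
\[
\int_{\{a\in B_1,\ b\in B_2,\ |u|>K_0s\}}|u|^p\,dP=o(s^p).
\]
Let $K=2K_0$. The left-hand side of \eqref{eq:goal} is the $P$-integral of $\rho(a)^p$ over $\{a\in B_1,\ \rho(a)>Ks\}$. On this set, by \eqref{eq:urho}, either $\rho(a)\le4v$, or $\rho(a)\le2|u|$ and $|u|>K_0s$. So the part where $b\in B_2$ contributes $o(s^p)$. The remaining part contributes at most $\sup_{B_1}\rho^p\int_{\#_3}|b-a|^p\,dP=o(s^p)$.
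\end{proof}

\subsection{The level set estimate}

\begin{proof}[Proof of Theorem \ref{thm:CZ}]
\step{1}{The configuration.} By Kantorovich duality, there is a Lipschitz function $f$ on $\Omega$ such that $x$ minimizes $f+\dO(\cdot,y)^p/p$ whenever $(x,y)\in\spt\pi$. Lift $f$ to $\R^d$. Every lift of a pair of $\spt\pi$ with $|x-y|=\dO(x,y)$ then belongs to $\Sigma$.

Glue an optimal plan for $W_q(dx,\lambda)$, the plan $\pi$, and an optimal plan for $W_q(\mu,dx)$ into a measure on quadruples $(a,x,y,b)$. Lift $a$ to $[0,L]^d$, and then lift each of $x,y,b$ as close as possible to the preceding point. Call the resulting measure $P_0$, and let $P$ be the sum of its images under the diagonal action of $\cG$. Then $(f,P)$ is a configuration, and $\rho$ and $V$ are $\cG$-invariant.

Put $\mathcal W=W_q^q(\lambda,dx)+W_q^q(\mu,dx)$, so that $\int v^q\,dP_0\les\mathcal W$. The triangle inequality for $W_p$ gives $\int|u|^p\,dP_0\les\int v^p\,dP_0$. By \eqref{eq:urho} and Jensen's inequality,
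\begin{equation}\label{eq:global}
\int_{\T_{2L}}V^q+L^d\Big(\fint_{\T_{2L}}\rho^p\Big)^{q/p}\les\mathcal W .
\end{equation}
Moreover $|u|\les v+\cM\rho(a)$ by \eqref{eq:urho}, and $D_\pi\les\cM\rho$ by Lemma \ref{lem:rho}(2). By the maximal theorem, it remains to prove that $\int_{\T_{2L}}\rho^q\les\mathcal W$.

\step{2}{A truncated maximal function.} Let $\theta>0$, to be chosen below, and let $K,\delta$ be given by Proposition \ref{prop:harm}. Define
\[
\rho_r(z)=\Big(\fint_{B_r(z)}\rho^p\Big)^{1/p},\qquad N(z)=\sup_{r>0}\min\big(\rho_r(z),\delta r\big),\qquad V^\ast=\cM(V^p)^{1/p}.
\]
The truncation discards the radii at which Proposition \ref{prop:harm} does not apply. The function $N$ is bounded. For every $r>N(z)/\delta$ we have $\rho(z)\le\rho_r(z)+2r\le N(z)+2r$. Hence
\begin{equation}\label{eq:rhoN}
\rho\le(1+2/\delta)N .
\end{equation}
Choose $s_0\simeq(\fint_{\T_{2L}}\rho^p)^{1/p}$ such that $\rho_r\le s_0$ for all $r\ge L/10$. We claim that for $s>s_0$ the set $E=\{N>(K+1)s,\ V^\ast\le\delta s\}\subset\T_{2L}$ satisfies
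\begin{equation}\label{eq:goodlambda}
|E|\les\theta\,|\{N>2^{-d}s\}| .
\end{equation}

For $z\in E$ there is $r_z>s/\delta$ with $\rho_{r_z}(z)>(K+1)s$. Let $R_z\in(r_z,L/10)$ be the largest radius with $\rho_{R_z}(z)=s$. Considering balls of radius $2R_z$, we see that $B_{R_z}(z)\subset\{N>2^{-d}s\}$. Vitali's lemma provides disjoint balls $B^l$ among these such that the enlarged balls $5B^l$ cover all the $B_{R_z}(z)$. Proposition \ref{prop:harm} applies to each $5B^l$. So the function $\chi=\rho^p\one_{\{\rho>Ks\}}\one_{\bigcup_l5B^l}$ satisfies
\[
\int_{\T_{2L}}\chi\les\theta s^p\sum_l|B^l|\le\theta s^p|\{N>2^{-d}s\}| .
\]
On the other hand, for $z\in E$ we have $\fint_{B_{r_z}(z)}\chi\ge((K+1)^p-K^p)s^p\ge s^p$. The weak type $(1,1)$ inequality for $\cM$ gives \eqref{eq:goodlambda}.

\step{3}{Conclusion.} Multiply \eqref{eq:goodlambda} by $s^{q-1}$ and integrate over $s>s_0$. We get
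\[
\int_{\T_{2L}}N^q\le CL^ds_0^q+C\theta\int_{\T_{2L}}N^q+C\delta^{-q}\int_{\T_{2L}}(V^\ast)^q ,
\]
with $C$ independent of $\theta$. Choose $\theta=1/(2C)$ and absorb the middle term. Since $q>p$, we have $\int(V^\ast)^q\les\int V^q$. Now \eqref{eq:global} and \eqref{eq:rhoN} give $\int_{\T_{2L}}\rho^q\les\mathcal W$.
\end{proof}

\subsection{Estimates for the Green matrix}\label{sec:green}
We return to the setting of Section \ref{sec:semi}, with $d\ge3$, $\varphi$ regular and all $m_i>0$. Let $D$ be the function $D_\pi$ of the optimal plan between $\sum_im_i\delta_{x_i}$ and $dx$. With $\lambda=\sum_i\delta_{x_i}$, set
\[
\Theta(z)=2+D(z)+\sup_{r\ge1}r^{-d-1}\lambda(B(z,r)),\qquad R_i=1+\sup_{y\in C_i}\dO(x_i,y).
\]
By \eqref{eq:Dprop}, we have $\dO(x_i,z)\les\Theta(z)$ if $\overline{C_i}$ meets $B(z,4)$, and $R_i\les\Theta(z)$ if $x_i\in B(z,1)$. We also put
\[
\alpha=1-\frac1{2d},\qquad\omega_i=m_i^\alpha+m_i,\qquad\cK(z,z')=(1+\dO(z,z'))^{1-d}.
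\]

\begin{lemma}\label{lem:local}
For all $z\in\Omega$, $y\in B(z,2)$, $r\le1$ and all $i$,
\begin{align}
\sigma(B(y,r))&\les\Theta(z)^Cr^{d-1},\label{eq:sigma}\\
\int_{B(z,1)}|\xi_i|^2\,d\sigma&\les m_i^{-\alpha}R_i^C\,\Theta(z)^C\,\cK(z,x_i)^2.\label{eq:localflow}
\end{align}
\end{lemma}

\begin{proof}
Let $\ell=\dO(x_i,\cdot)$ on $C_i$, so that $|\nabla\psi|=\ell^{p-1}$. The lift of $\psi$ is the locally finite minimum of the functions $c(\cdot-x)-\varphi_i$, where $x$ runs over the lifts of $x_i$. These functions belong to $C^1\cap W^{2,1}_{\rm loc}$. Hence $\nabla\psi$ has locally bounded variation. The interface between the regions of two lifted points $x,x'$ contributes $-|\nabla c(\cdot-x)-\nabla c(\cdot-x')|\,\Hd$ to $\Delta\psi$. Discarding the interfaces between lifts of the same point, we obtain, for the lifts to $\R^d$,
\[
\sigma\le-\Delta\psi+(d+p-2)\ell^{p-2}.
\]
Test this with a cutoff function for $B_r(y)$ in $B_{2r}(y)$. On $B(z,4)$ we have $\ell\les\Theta(z)$, and at most $C\Theta(z)^{d+2}$ cells meet this ball. Since $\int_{B_{2r}(y)}\dO(x_i,\cdot)^{-1}\les r^{d-1}$ for each $i$, we get
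\[
\sigma(B(y,r))\les\Theta(z)^{p-1}\Big(r^{d-1}+\int_{B_{2r}(y)}\ell^{-1}\Big)\les\Theta(z)^Cr^{d-1}.
\]

We turn to \eqref{eq:localflow}. If $\dO(z,x_i)\ge4R_i$, then $|\xi_i|\les\cK(z,x_i)$ on $B(z,1)$ by \eqref{eq:xi}. The claim then follows from \eqref{eq:sigma} and $m_i\les R_i^d$. Otherwise $\cK(z,x_i)\ges R_i^{1-d}$. By \eqref{eq:xi} and the Cauchy--Schwarz inequality,
\[
|\xi_i(z')|^2\les\fint_{C_i}\dO(z',y)^{\frac12-d}dy\fint_{C_i}\dO(z',y)^{\frac32-d}dy\les m_i^{-\alpha}\fint_{C_i}\dO(z',y)^{\frac32-d}dy .
\]
Since $d-\frac32<d-1$, \eqref{eq:sigma} and a dyadic decomposition give $\int_{B(z,1)}\dO(z',y)^{\frac32-d}d\sigma(z')\les\Theta(z)^C$ for every $y\in\Omega$. This proves \eqref{eq:localflow}.
\end{proof}

\begin{proposition}\label{prop:green}
We have
\[
\sum_{i,j}\omega_i\omega_jG_{ij}^2\les\Lambda_L\int_\Omega\Theta^C,\qquad\Tr G\les\sum_im_i^{-\frac{1+\alpha}2}+\int_\Omega\Theta^C .
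\]
\end{proposition}

\begin{proof}
For symmetric matrices, $0\le A\le B$ implies $\Tr A^2\le\Tr AB\le\Tr B^2$. Conjugating with ${\rm diag}(\omega_i^{1/2})$ and using \eqref{eq:principles}, we see that it is enough to prove both estimates with $M$ in place of $G$.

Since $\sigma\les\int_\Omega\sigma\llcorner B(z,1)\,dz$ and $\omega_im_i^{-\alpha}\les R_i$, \eqref{eq:localflow} and the Cauchy--Schwarz inequality on each ball give
\[
(\omega_i\omega_j)^{1/2}|M_{ij}|\les R_i^CR_j^C\int_\Omega\Theta(z)^C\cK(z,x_i)\cK(z,x_j)\,dz .
\]
Sums over the points can be replaced by integrals. Indeed, $\sum_{x_i\in B(z',1)}R_i^C\les\Theta(z')^{C+1}$, and $\cK(\cdot,x_i)\simeq\cK(\cdot,z')$ for $x_i\in B(z',1)$. Thus, with $z_5=z_1$,
\begin{align*}
\sum_{i,j}\omega_i\omega_jM_{ij}^2&\les\int_{\Omega^4}\prod_{l=1}^4\Theta(z_l)^C\cK(z_l,z_{l+1})\,dz_1\cdots dz_4\\
&\le\int_\Omega\Theta(z_1)^{4C}\int_\Omega\Big(\int_\Omega\cK(z_1,z_2)\cK(z_2,z_3)\,dz_2\Big)^2dz_3\,dz_1 ,
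\end{align*}
by the arithmetic-geometric mean inequality and cyclic symmetry. As $d\ge3$, the innermost integral is $\les(1+\dO(z_1,z_3))^{2-d}$. The first estimate follows from
\[
\int_\Omega(1+\dO(z_1,z_3))^{4-2d}\,dz_3\les\Lambda_L .
\]

For the second, note that $\int_\Omega\cK(z,z')^2dz\les1$. By \eqref{eq:localflow} and the inequalities of Young and Jensen,
\[
M_{ii}\les m_i^{-\alpha}R_i^C\int_\Omega\Theta^C\cK(\cdot,x_i)^2\les m_i^{-\frac{1+\alpha}2}+R_i^{C'}\int_\Omega\Theta^{C'}\cK(\cdot,x_i)^2
\]
for some $C'=C'(d,p)$. We sum over $i$ as before.
\end{proof}

To bound $G$ from below we need test vectors of small energy. The conductance between two nearby points can be very large, so we make these vectors constant on small clusters.

\begin{lemma}\label{lem:test}
Let $e\colon\Omega\to[-1,1]$ be $\varepsilon$-Lipschitz. There is $h\in[-1,1]^n$ with $|h_i-e(x_i)|\le\varepsilon$ for all $i$ and $\langle h,\cL h\rangle\les\varepsilon^2\int_\Omega\Theta^C$.
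\end{lemma}

\begin{proof}
Let $N_i=\lambda(B(x_i,2))$, and link $x_i$ to $x_j$ if $\dO(x_i,x_j)<1/\max(N_i,N_j)$. The connected component of $x_i$ is contained in $B(x_i,1)$. Otherwise, follow a self-avoiding path from $x_i$ until it first leaves this ball. It has at most $\lambda(B(x_i,1))$ steps, each shorter than $1/\lambda(B(x_i,1))$, which is absurd. Choose one point in each component, and let $h_i$ be the value of $e$ at the point chosen in the component of $x_i$.

Let $y\in\Gamma_{ij}\cap B(z,1)$ with $h_i\ne h_j$, and let $x,x'$ be the lifts of $x_i,x_j$ nearest to $y$. Then $|y-x|+|y-x'|\les\Theta(z)$. Hence $|h_i-h_j|\les\varepsilon\Theta(z)$ and $N_i+N_j\les\Theta(z)^C$. As $x_i$ and $x_j$ are not linked, $|x-x'|\ges\Theta(z)^{-C}$, and therefore
\[
|\nabla c_{ij}(y)|\simeq(|y-x|+|y-x'|)^{p-2}|x-x'|\ges\Theta(z)^{-C}.
\]
By \eqref{eq:sigma},
\[
\langle h,\cL h\rangle=\sum_{i<j}\int_{\Gamma_{ij}}\frac{(h_i-h_j)^2}{|\nabla c_{ij}|^2}\,d\sigma\les\varepsilon^2\int_\Omega\Theta(z)^C\sigma(B(z,1))\,dz\les\varepsilon^2\int_\Omega\Theta^C.\qedhere
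\]
\end{proof}

\section{Higher integrability of the displacement}\label{sec:higher}

From now on $d\ge3$, and $\lambda,\mu$ are the random measures of the introduction. We use the classical estimate
\begin{equation}\label{eq:classical}
\EE\,W_q^q(\lambda,dx)\les n\qquad\text{for every }q\ge1,
\end{equation}
see \cite{GT} and the references therein. It is stated there on the cube, and the case of the torus follows because the distance is smaller.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $q>p$, take expectations in Theorem \ref{thm:CZ} and use \eqref{eq:classical}. Smaller exponents follow from H\"older's inequality.
\end{proof}

We now transfer this bound to a semi-discrete problem. Let $w_1,\dots,w_n$ be i.i.d.\ exponential variables of mean one, independent of $X=(X_i)$. Then $m=nw/|w|$ is uniform on $\Delta_n$ and independent of $|w|$. From now on $\varphi,\psi,C_i,G,D,\Theta$ denote the objects of Sections \ref{sec:semi} and \ref{sec:green} for the points $X_i$ and the masses $m_i$. Put
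\[
H=\frac np\,F_{L,p},\qquad S=\sum_iw_i\varphi_i .
\]

Let $-\varphi_i^Y$ be the minimal cost, for $\dO^p/p$, of matching $Y_1,\dots,Y_{n-1}$ with $(X_j)_{j\ne i}$. Optimizing over the partner of $Y_n$ gives $H=\psi_{\varphi^Y}(Y_n)$. The next statement is due to Xu \cite[proof of Theorem 2]{Xu}; see Appendix \ref{app:dirichlet} for a proof.

\begin{proposition}\label{prop:dirichlet}
Conditionally on $X$, the vector $m(\varphi^Y)$ is uniform on $\Delta_n$.
\end{proposition}

The masses determine the normalized potential. Therefore
\begin{equation}\label{eq:cavity}
H-\EE[H\,|\,X,Y_1,\dots,Y_{n-1}]=\psi^Y(Y_n),\qquad\text{where }\psi^Y=\psi_{\varphi^Y}-\fint_\Omega\psi_{\varphi^Y},
\end{equation}
and $\psi^Y$ is independent of $Y_n$ and has the law of $\psi$. Moreover, $Y_n$ is matched to $X_i$ whenever it lies in the $i$-th cell of $\varphi^Y$. Since the $Y_j$ are exchangeable, the optimal matching is a.s.\ unique and, for every $q\ge1$,
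\begin{equation}\label{eq:edgelaw}
\EE\Big[\int\dO^q\,d\pi_p\,\Big|\,X\Big]=\EE\Big[\sum_i\int_{C_i}\dO(X_i,y)^q\,dy\,\Big|\,X\Big].
\end{equation}
Taking $q=p$ and using \eqref{eq:dualcost} and $\EE|w|=n$, we recover Xu's averaging identity
\begin{equation}\label{eq:averaging}
\EE[H\,|\,X]=\EE[S\,|\,X].
\end{equation}

\begin{lemma}\label{lem:Theta}
For all $q,s\ge1$, we have $\EE\big[\big(\int_\Omega\Theta^q\big)^s\big]\les n^s$.
\end{lemma}

\begin{proof}
By Jensen's inequality we may take $s=1$ and $q>p$. Theorem \ref{thm:CZ}, applied to $\sum_im_i\delta_{X_i}$ and $dx$, gives
\[
\int_\Omega D^q\les W_q^q\Big(\sum_im_i\delta_{X_i},dx\Big)\le\sum_i\int_{C_i}\dO(X_i,y)^q\,dy.
\]
The expectation of the right-hand side is $\les n$ by \eqref{eq:edgelaw} and Theorem \ref{thm:main}. For $r\ge1$, the binomial variable $\lambda(B(z,r))$ has $L^q$-norm $\les r^d$. Summing over dyadic $r$, we see that the supremum in the definition of $\Theta(z)$ has $L^q$-norm $\les1$.
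\end{proof}

\section{The concentration result}\label{sec:concentration}

We may assume that $L$ is large, depending on $d$, $p$ and the moment considered. Only finitely many values of $L$ are excluded in this way. For these, Theorem \ref{thm:concentration} holds because $F_{L,p}$ is a bounded, continuous and nonconstant function of the points.

\subsection{Calculus in the weights}
Let $\Phi=\Phi(X,w)$ take values in a separable Hilbert space. We call $\Phi$ \emph{$i$-admissible} if it is locally Lipschitz in $w$, if $\|\Phi\|/(1+|w|)$ is bounded, and if the limit $\Phi^{(i)}=\lim_{w_i\to0}\Phi$ exists and does not depend on $X_i$. By Lemma \ref{lem:derivative}, $\psi$, $S$ and $\varphi_j$ for $j\ne i$ are $i$-admissible. For such functions, the derivative in $w_i$ also controls the dependence on $X_i$.

\begin{lemma}\label{lem:calculus}
If $\Phi$ is $i$-admissible for every $i$, then
\begin{equation}\label{eq:poincare}
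\EE\|\Phi-\EE\Phi\|^2\les\EE\sum_i(w_i^\alpha+w_i)\|\partial_i\Phi\|^2 .
\end{equation}
If $\Phi$ is real and $i$-admissible with $\EE|\partial_i\Phi|<\infty$, and $e$ is bounded with $\int_\Omega e=0$, then
\begin{equation}\label{eq:ibp}
\EE[e(X_i)\Phi]=\EE[e(X_i)\,\partial_i\Phi].
\end{equation}
\end{lemma}

\begin{proof}
Freeze all variables but $w_i$, so that $\Phi-\Phi^{(i)}=\int_0^{w_i}\partial_i\Phi(t)\,dt$. By Fubini's theorem, the average of this quantity over $w_i$ equals that of $\partial_i\Phi$. Since $\EE[e(X_i)\Phi^{(i)}]=0$, we get \eqref{eq:ibp}. Next,
\[
\|\Phi-\Phi^{(i)}\|^2\le\frac{w_i^{1-\alpha}}{1-\alpha}\int_0^{w_i}t^\alpha\|\partial_i\Phi(t)\|^2dt,\qquad t^\alpha\int_t^\infty r^{1-\alpha}\exp(-r)\,dr\les(t^\alpha+t)\exp(-t).
\]
Hence $\EE\|\Phi-\Phi^{(i)}\|^2\les\EE[(w_i^\alpha+w_i)\|\partial_i\Phi\|^2]$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} for the independent pairs $(X_i,w_i)$, applied to each coordinate of $\Phi$, gives $\EE\|\Phi-\EE\Phi\|^2\le\sum_i\EE\|\Phi-\Phi^{(i)}\|^2$. This proves \eqref{eq:poincare}.
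\end{proof}

\subsection{The size of the potential}
In what follows, $\|\cdot\|$ is the norm of $L^2(\Omega)$.

\begin{proposition}\label{prop:potential}
For every $s\ge1$, we have $\EE\|\psi\|^{2s}\les(n\Lambda_L)^s$.
\end{proposition}

\begin{proof}
\step{1}{Fluctuations.} By \eqref{eq:derivative} and Proposition \ref{prop:green},
\[
\mathcal E:=\sum_i(w_i^\alpha+w_i)\|\partial_i\psi\|^2\les\Big(1+\frac n{|w|}\Big)^2\sum_{i,j}\omega_i\omega_jG_{ij}^2\les\Big(1+\frac n{|w|}\Big)^2\Lambda_L\int_\Omega\Theta^C .
\]
Any given moment of $n/|w|$ is bounded for large $n$. By Lemma \ref{lem:Theta},
\begin{equation}\label{eq:dirichletform}
\EE\,\mathcal E^s\les(n\Lambda_L)^s .
\end{equation}
Let $\beta=\EE\psi$, a bounded function with $\int_\Omega\beta=0$. By \eqref{eq:poincare},
\begin{equation}\label{eq:biasvariance}
\EE\|\psi\|^2\le\|\beta\|^2+Cn\Lambda_L .
\end{equation}

\step{2}{The mean.} On the torus, $\beta=0$ by translation invariance. On the cube we use the symmetry between the two samples. By \eqref{eq:cavity}, $\EE[\beta(Y_n)H]=\|\beta\|^2/n$, and so $\EE[\beta(X_i)H]=\|\beta\|^2/n$ for each $i$. By \eqref{eq:averaging}, \eqref{eq:ibp} and $\partial_iS=\varphi_i$,
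\[
\|\beta\|^2=\EE\sum_i\beta(X_i)\varphi_i .
\]
We also have $\|\beta\|^2=\EE\int_\Omega\beta\psi$. The two expressions nearly cancel when added, because $\varphi_i$ is close to $-\psi(X_i)$. To make this precise, let $T(y)=X_{i(y)}$ be the optimal map for $W_{2p}(dx,\lambda)$. Then
\begin{equation}\label{eq:cancel}
2\|\beta\|^2=\EE\int_\Omega\Big[\beta(Ty)\big(\varphi_{i(y)}+\psi(y)\big)+\big(\beta(y)-\beta(Ty)\big)\psi(y)\Big]dy .
\end{equation}

Let $U(y)=D(y)+\dO(y,Ty)$. By \eqref{eq:classical} and Lemma \ref{lem:Theta}, $\EE\int_\Omega U^{2p}\les n$. By \eqref{eq:Dprop}, $|\nabla\psi|\le(D(y)+\dO(y,\cdot))^{p-1}$, so that
\[
|\psi(y)-\psi(y')|\le(D(y)+\dO(y,y'))^p\qquad\text{for all }y,y'\in\Omega.
\]
Taking expectations for fixed $y,y'$, and then $y'=Ty$, we get $|\beta(y)-\beta(Ty)|\les\EE[U(y)^p]+U(y)^p$. Next, choose $y'\in C_{i(y)}$. Then $\dO(Ty,y')\le U(y)$ by \eqref{eq:Dprop}, and $\varphi_{i(y)}=c_{i(y)}(y')-\psi(y')$. Hence $|\varphi_{i(y)}+\psi(y)|\les U(y)^p$. Finally,
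\[
\EE\int_\Omega\beta(Ty)^2dy=\EE\sum_i\beta(X_i)^2=\|\beta\|^2\le\EE\|\psi\|^2.
\]
The Cauchy--Schwarz inequality in \eqref{eq:cancel} now gives $\|\beta\|^2\les(n\,\EE\|\psi\|^2)^{1/2}$. Together with \eqref{eq:biasvariance}, this proves the case $s=1$.

\step{3}{Higher moments.} For $s\ge2$, apply \eqref{eq:poincare} to $\|\psi\|^s$. We obtain
\[
\EE\|\psi\|^{2s}\le\big(\EE\|\psi\|^s\big)^2+C\,\EE\big[\|\psi\|^{2s-2}\mathcal E\big].
\]
Since $\psi$ is bounded, Young's inequality gives $\EE\|\psi\|^{2s}\les(\EE\|\psi\|^s)^2+\EE\,\mathcal E^s$. By \eqref{eq:dirichletform} and induction, the claim holds when $s$ is a power of two, and hence for all $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:concentration}}
We have to show that $\EE[|H-\EE H|^q]^{1/q}\simeq(n\Lambda_L)^{1/2}$. By H\"older's inequality, it is enough to prove the upper bound for $q\ge6$ and the lower bound for $q=2$.

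\step{1}{The upper bound.} Reveal the $2n$ points one at a time. Let $(\mathcal F_l)$ be the resulting filtration and $Z_l$ the martingale increments of $H$. Rosenthal's inequality \cite[Theorem 2.12]{HH} states that
\[
\EE|H-\EE H|^q\les\EE\Big(\sum_l\EE[Z_l^2|\mathcal F_{l-1}]\Big)^{q/2}+\sum_l\EE|Z_l|^q .
\]
Let $\EE^{(l)}$ denote integration over the $l$-th point only. Then $Z_l=\EE[H-\EE^{(l)}H\,|\,\mathcal F_l]$. By symmetry and \eqref{eq:cavity}, $\EE^{(l)}|H-\EE^{(l)}H|^r$ has the law of $\fint_\Omega|\psi|^r$ for every $r\ge1$. The inequalities of Jensen and Minkowski therefore give
\[
\EE|H-\EE H|^q\les\EE\|\psi\|^q+\EE\int_\Omega|\psi|^q .
\]
The first term is $\les(n\Lambda_L)^{q/2}$ by Proposition \ref{prop:potential}. For the second we use the Poincar\'e inequality in $\Omega$, the bound $|\nabla\psi|\le D^{p-1}$ and Lemma \ref{lem:Theta}:
\[
\EE\int_\Omega|\psi|^q\les L^q\,\EE\int_\Omega D^{(p-1)q}\les L^{q+d}\le n^{q/2}.
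\]
The last inequality holds because $q\ge6$ and $d\ge3$.

\step{2}{Projection on Fourier modes.} For $k\in\frac{2\pi}L\{1,2,\dots\}^d$ let $e_k(x)=\prod_{l=1}^d\cos(k_lx_l)$. On either domain these functions are orthogonal, have mean zero and mean square $2^{-d}$, and are $|k|$-Lipschitz. Hence the variables
\[
A_k=\sum_{i\ne j}e_k(X_i)e_k(X_j)
\]
are centred and orthogonal, with $\EE A_k^2\le n^2$. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\Var(H)\ge n^{-2}\sum_k\big(\EE[HA_k]\big)^2 .
\end{equation}
The density of $m_i$ is bounded by one, and $\frac{1+\alpha}2<1$. So Proposition \ref{prop:green} and Lemma \ref{lem:Theta} give
\begin{equation}\label{eq:trace}
\EE\Tr G\les n .
\end{equation}
In particular $\partial_j\varphi_i$ is integrable, since $|G_{ij}|\le\Tr G$ and $|w|$ is independent of $(X,G)$, with $\EE[n/|w|]=n/(n-1)$.

Fix $k$ and write $a_i=e_k(X_i)$. For $i\ne j$ we use \eqref{eq:averaging}, then \eqref{eq:ibp} for $a_jS$ in the variable $i$, and then \eqref{eq:ibp} for $a_i\varphi_i$ in the variable $j$:
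\[
\EE[a_ia_jH]=\EE[a_ia_jS]=\EE[a_ia_j\varphi_i]=\frac n{n-1}\,\EE[a_ia_jG_{ij}].
\]
Summing over $i\neq j$ and using \eqref{eq:trace} for the missing diagonal, we obtain
\begin{equation}\label{eq:chaos}
\EE[HA_k]\ge\EE\langle a,Ga\rangle-Cn .
\end{equation}

\step{3}{The lower bound.} Let $h$ be given by Lemma \ref{lem:test} for $e=e_k$. By Lemma \ref{lem:Theta}, $\EE\langle h,\cL h\rangle\les|k|^2n$. If $|k|\le2^{-d-2}$ and $n$ is large, then
\[
\EE\sum_ia_i(h_i-\bar h)\ge\EE\sum_ia_i^2-|k|n-\EE\Big|\sum_ia_i\Big|\ge2^{-d}n-|k|n-\sqrt n\ge2^{-d-1}n .
\]
We insert $th$ in \eqref{eq:principles}, take expectations and optimize over the deterministic number $t>0$:
\[
\EE\langle a,Ga\rangle\ge\sup_{t>0}\big(2^{-d}tn-Ct^2|k|^2n\big)\ges n|k|^{-2}.
\]
By \eqref{eq:chaos}, there is $k_0=k_0(d,p)>0$ such that $\EE[HA_k]\ges n|k|^{-2}$ for $|k|\le k_0$. For large $L$, \eqref{eq:bessel} then gives
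\[
\Var(H)\ges\sum_{|k|\le k_0}|k|^{-4}\simeq L^4\sum_{\substack{j\in\{1,2,\dots\}^d\\ 2\pi|j|\le k_0L}}|j|^{-4}\simeq n\Lambda_L .
\]
This completes the proof.\qed

\appendix

\section{The law of the cell volumes}\label{app:dirichlet}

Xu \cite{Xu} proves Proposition \ref{prop:dirichlet} by computing mixed moments with a counting argument. Since the Laplacian $\cL$ is at hand, we use the matrix-tree theorem instead. A related change of variables appears in Mordant's work \cite{Mordant} on the assignment problem with independent costs.

\begin{proof}[Proof of Proposition \ref{prop:dirichlet}]
Fix distinct points $X_i=x_i$. In this proof we represent vectors modulo constants by imposing $\varphi_n=0$. Let $\mathsf t=(\{i_l,j_l\})_{l<n}$ be an ordered list of the edges of a spanning tree on $\{1,\dots,n\}$. The linear map $\varphi\mapsto(\varphi_{i_l}-\varphi_{j_l})_{l<n}$ has determinant $\pm1$. Let $\varphi^{\mathsf t}$ be the solution of
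\[
\varphi_{i_l}-\varphi_{j_l}=c_{i_lj_l}(Y_l),\qquad l=1,\dots,n-1,
\]
and let $E_{\mathsf t}$ be the event that $Y_l\in\Gamma_{i_lj_l}(\varphi^{\mathsf t})$ for all $l<n$.

We claim that $\varphi^{\mathsf t}=\varphi^Y$ modulo constants on $E_{\mathsf t}$. Any matching of $(Y_l)_{l<n}$ with $(x_j)_{j\ne i}$ costs at least
\[
\sum_{j\ne i}\varphi_j^{\mathsf t}+\sum_{l<n}\psi_{\varphi^{\mathsf t}}(Y_l).
\]
Equality is attained by rooting the tree at $i$ and matching $Y_l$ with the endpoint of the $l$-th edge which is farther from the root. So $\varphi_i^Y-\varphi_i^{\mathsf t}$ does not depend on $i$, as claimed. Since the sets $\Gamma_{ij}(\varphi^Y)$ are disjoint, the events $E_{\mathsf t}$ are disjoint too.

For a Borel set $A\subset\R^{n-1}$, the coarea formula in each variable $Y_l$ gives
\[
\PP\big(E_{\mathsf t}\cap\{\varphi^{\mathsf t}\in A\}\big)=n^{1-n}\int_A\prod_{l<n}\kappa_{i_lj_l}(\varphi)\,d\varphi .
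\]
Each tree has $(n-1)!$ orderings. By the matrix-tree theorem, the sum of these products over $\mathsf t$ is $(n-1)!\det(\cL_{ij})_{i,j<n}$. This determinant is a.e.\ the Jacobian of the Lipschitz map $\varphi\mapsto(m_i)_{i<n}$, which is injective on $m^{-1}(\Delta_n)$. Take $A=m^{-1}(B)$ for a Borel set $B\subset\Delta_n$, and measure volumes in the first $n-1$ coordinates. The area formula gives
\[
\PP\Big(\bigcup_{\mathsf t}E_{\mathsf t}\cap\{m(\varphi^Y)\in B\}\Big)=(n-1)!\,n^{1-n}|B|=\frac{|B|}{|\Delta_n|}.
\]
The choice $B=\Delta_n$ shows that $\bigcup_{\mathsf t}E_{\mathsf t}$ has probability one, and the result follows.
\end{proof}

\end{document}
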